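# A quadratic bound for the Erdős–Graham problem on monochromatic odd cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Graham asked for the least $L(k)$ such that every $k$-edge-colouring of $K_{2^k+1}$ contains a monochromatic odd cycle of length at most $L(k)$. The best known upper bound, due to Janzer and Yip, is $O(k^{3/2}2^{k/2})$. We prove that $L(k)\le 100k^2$. The proof glues alternating cutoff functions on bipartite balls into matrix-valued approximate bipartitions, and then replaces the pigeonhole principle by a dimension count that tolerates small errors. We also show that the $k$-th strong power of the complement of $C_{2n+1}$ has independence number exactly $2^k$ for all $k\le n/8$.

## 1. Introduction

The edges of $K_{2^k}$ can be partitioned into $k$ bipartite graphs, but those of $K_{2^k+1}$ cannot. In 1973 Erdős and Graham [4] asked for the growth of $L(k)$, the least integer such that every $k$-edge-colouring of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $L(k)$. This is Problem 609 in Bloom's list of Erdős problems.

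**Previous results.** Day and Johnson [3] proved that $L(k)\ge 2^{\Omega(\sqrt{\log k})}$. Girão and Hunter [5] gave the first nontrivial upper bound, $L(k)\le 2^k/k^{1-o(1)}$. Janzer and Yip [8] used the Lovász theta function to prove
$$L(k)=O(k^{3/2}2^{k/2}).$$
Luo and Xu [11] record this as the best known bound in September 2026. Shorter cycles are known to exist in colourings of complete graphs on $(1+\delta)2^k$ vertices [1, 5, 8], but those bounds are exponential in $k$ when $\delta=2^{-k}$.

**New results.** We show that $L(k)$ grows at most polynomially.

**Theorem 1.** *For every $k\ge1$, every $k$-edge-colouring of $K_{2^k+1}$ contains a monochromatic odd cycle of length at most $100k^2$.*

We prove a more general statement. In an edge-coloured complete graph, let $d(v)$ be the number of colours on the edges at $v$. If every colour class is bipartite, the classical argument of Hansel [7] and of Katona and Szemerédi [9] gives $\sum_v2^{-d(v)}\le1$. The same inequality, with no error term, holds when only short odd cycles are forbidden.

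**Theorem 2.** *Colour the edges of $K_n$, $n\ge2$, with any number of colours. Put*
$$D=\max_v d(v),\qquad m=\lceil\log_{3/2}n\rceil,\qquad w=12\big(D+\lfloor\log_2n\rfloor\big).$$
*If there is no monochromatic odd cycle of length at most $2m(w+1)+1$, then*
$$\sum_v2^{-d(v)}\le1 .$$

*Proof of Theorem 1 from Theorem 2.* The case $k=1$ is trivial. Let $k\ge2$ and $n=2^k+1$. Since $D\le k$, we have $\sum_v2^{-d(v)}>1$ and $w\le24k$. Since $(9/4)^k\ge n$, we have $m\le2k$. Hence there is a monochromatic odd cycle of length at most $4k(24k+1)+1\le100k^2$. ∎

This deduction uses only that each vertex sees at most $k$ colours, so Theorem 1 also holds for such local colourings.

The method applies to a related question in zero-error information theory. Write $\boxtimes$ for the strong product and $\alpha$ for the independence number. Bohman and Holzman [2] showed that $\alpha(\overline{C}_{2n+1}^{\,\boxtimes k})>2^k$ for $k=2^{n-1}$. Zhu [13], with a construction equivalent to that of [3], showed this for some $k=\exp(O(\log^2n))$. In the other direction, Lovász's bound [10] gives $\alpha(\overline{C}_{2n+1}^{\,\boxtimes k})=2^k$ only for $k$ up to $(2+o(1))\log_2n$. We extend this range from logarithmic to linear.

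**Theorem 3.** *If $n_1,\dots,n_k$ are positive integers with $\sum_i1/n_i\le1/8$, then*
$$\alpha\big(\overline C_{2n_1+1}\boxtimes\dots\boxtimes\overline C_{2n_k+1}\big)=2^k .$$

**The method and its sources.** Our starting point is the "cone vector" that Wang [12, Section 5] uses to bound the least eigenvalue of a regular graph of large odd girth. On a bipartite ball with centre $z$, multiply $(-1)^{\operatorname{dist}(z,v)}$ by a cutoff that decreases slowly to zero. The resulting function $q$ has $q(u)+q(v)$ small on every edge $uv$ of the whole graph.

We glue such functions together using anticommuting matrices, as in the Jordan–Wigner construction. For each colour, this assigns to every vertex a subspace of *exactly* half the ambient dimension, and adjacent vertices receive nearly orthogonal subspaces. The balls are chosen by weighted ball growing, versions of which were used for this problem in [1, 5].

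We then take tensor products over the colours, in the spirit of the bounds of Lovász [10] and Haemers [6]. Each vertex now has a subspace of relative dimension $2^{-k}$. The main new step, Proposition 5, shows that these subspaces are linearly independent as soon as the errors at each vertex *sum* to a small constant. So an error of order $1/k$ per colour is affordable, whereas the argument of [8] needs an exponentially small one.

Apart from the finite minimax theorem, the proofs are self-contained.

## 2. A stable dimension count

All vector spaces are nonzero, finite-dimensional and Euclidean. For operators, $\|\cdot\|$ is the operator norm, and $A\preceq B$ means that $B-A$ is positive semidefinite. We measure errors as follows.

**Definition.** Let $G$ be a graph on a finite set $V$. Let $F$ assign an operator $F(u,v)$ on a space $H$ to each ordered pair of adjacent vertices, and let $\varepsilon:V\to[0,\infty)$. We say that $F$ has *cost at most $\varepsilon$* if there are finitely many maps $A_\beta,B_\beta:V\to\operatorname{End}(H)$ such that, with
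$$E(u,v)=\sum_\beta A_\beta(u)^{\mathsf T}B_\beta(v)\qquad(u,v\in V),$$
the following hold:

* **(C1)** $E(u,v)=F(u,v)$ whenever $u$ and $v$ are adjacent;
* **(C2)** $E(v,v)=0$ for every $v$;
* **(C3)** $\sum_\beta\|A_\beta(v)\|^2\le\varepsilon(v)$ and $\sum_\beta\|B_\beta(v)\|^2\le\varepsilon(v)$ for every $v$.

The values of $E$ on distinct non-adjacent pairs are not prescribed. If $F$ and $F'$ have costs at most $\varepsilon$ and $\varepsilon'$, then $F+F'$ has cost at most $\varepsilon+\varepsilon'$, by concatenating the two families of maps.

**Lemma 4.** *Give each vertex $v$ a label $\ell(v)$. Let $\Pi$ be a finite set of ordered pairs of distinct labels, in which each label occurs at most twice as a first entry and at most twice as a second entry. Let $\delta>0$. For each $(s,t)\in\Pi$ and each vertex $u$ with label $s$, let $F_{s,t}(u)$ be an operator of norm at most $\delta$. For adjacent $u,v$ put*
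$$F(u,v)=\begin{cases}F_{\ell(u),\ell(v)}(u)&\text{if }(\ell(u),\ell(v))\in\Pi,\\0&\text{otherwise.}\end{cases}$$
*Then $F$ has cost at most $2\delta\mathbf 1_Y$, where $Y$ is the set of vertices whose label occurs in $\Pi$.*

*Proof.* For $(s,t)\in\Pi$, let $A_{s,t}(u)=\delta^{-1/2}F_{s,t}(u)^{\mathsf T}$ if $\ell(u)=s$, and let $B_{s,t}(v)=\delta^{1/2}I$ if $\ell(v)=t$. Set both maps to zero elsewhere. Then (C1) is immediate, and (C2) holds because $s\ne t$. Each sum in (C3) has at most two nonzero terms, each at most $\delta$, and it has none when $v\notin Y$. ∎

**Proposition 5.** *Let $G_1,\dots,G_k$ be graphs on a finite set $V$ whose union is complete. For each $i$, let $P_i(v)$, $v\in V$, be orthogonal projections on a space $H_i$, let $c_i\ge1$, and let $\varepsilon_i:V\to[0,\infty)$. Suppose that:*

* **(a)** *on $G_i$, the function $(u,v)\mapsto P_i(u)P_i(v)$ has cost at most $\varepsilon_i$;*
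* **(b)** *$G_i$ has a random independent set $J_i$ with $\Pr(v\in J_i)\ge1/c_i$ for every $v$;*
* **(c)** *$\sum_ic_i\varepsilon_i(v)\le2/5$ for every $v$.*

*Then the subspaces $\bigotimes_i\operatorname{ran}P_i(v)$, $v\in V$, are linearly independent. In particular,*
$$\sum_{v\in V}\prod_{i=1}^k\frac{\operatorname{rank}P_i(v)}{\dim H_i}\le1 .$$

*Proof.* Regard an operator on $H_i$ as an operator on $H=H_1\otimes\dots\otimes H_k$ acting on the $i$-th factor. Operators belonging to different indices then commute. For $T\subseteq[k]$ put $P_T(v)=\prod_{i\in T}P_i(v)$. This is an orthogonal projection, and $P_\varnothing(v)=I$. Call $U\subseteq V$ a *$T$-clique* if any two distinct vertices of $U$ are adjacent in some $G_i$ with $i\in T$.

For any finite family of orthogonal projections $Q_v$ and any $M\ge0$,
$$\sum_vQ_v\preceq MI\quad\Longleftrightarrow\quad\Big\|\sum_vQ_vy_v\Big\|^2\le M\sum_v\|y_v\|^2\ \text{ for all }(y_v).\tag{1}$$
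Indeed, the map $\Lambda:(y_v)\mapsto\sum_vQ_vy_v$ satisfies $\Lambda\Lambda^{\mathsf T}=\sum_vQ_v$, so both sides say that $\|\Lambda\|^2\le M$.

Let $\eta=e^{2/5}-1$, and note that $\eta<1/2$.

**Claim.** *For every $T\subseteq[k]$, every $T$-clique $U$ and all vectors $x_v\in\operatorname{ran}P_T(v)$,*
$$\bigg|\,\Big\|\sum_{v\in U}x_v\Big\|^2-\sum_{v\in U}\|x_v\|^2\bigg|\le2\eta\sum_{v\in U}\|x_v\|^2.\tag{2}$$

Since $2\eta<1$, the case $T=[k]$, $U=V$ shows that $\sum_vx_v=0$ forces every $x_v=0$. This proves the proposition. Note also that, by (1), the claim for a pair $(T,U)$ implies
$$\sum_{v\in U}P_T(v)\preceq2I.\tag{3}$$

We prove the claim by induction on $|T|$. If $T=\varnothing$, then $|U|\le1$ and (2) is trivial. Let $T\neq\varnothing$, and fix $U$ and the vectors $x_v$.

*Step 1: dropping colours.* Let $\varnothing\ne S\subseteq T$ and put $c_S=\prod_{i\in S}c_i$. Sample the sets $J_i$, $i\in S$, independently, and let $U'=U\cap\bigcap_{i\in S}J_i$. Each $v\in U$ lies in $U'$ with probability at least $1/c_S$. The set $U'$ spans no edge of any $G_i$ with $i\in S$, so it is a $(T\setminus S)$-clique. The induction hypothesis, in the form (3), gives
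$$\sum_{v\in U}P_{T\setminus S}(v)\ \preceq\ c_S\,\mathbb E\sum_{v\in U'}P_{T\setminus S}(v)\ \preceq\ 2c_SI.\tag{4}$$

*Step 2: an exact identity.* Let $E_i(u,v)=\sum_\beta A_{i,\beta}(u)^{\mathsf T}B_{i,\beta}(v)$ be the kernel given by (a). For $u,v\in U$,
$$\prod_{i\in T}\big(P_i(u)P_i(v)-E_i(u,v)\big)=\begin{cases}P_T(v)&\text{if }u=v,\\0&\text{if }u\ne v.\end{cases}$$
The first case follows from (C2). In the second case, $u$ and $v$ are adjacent in some $G_i$ with $i\in T$, and that factor vanishes by (C1).

Expand the product, apply it to $x_v$, take the inner product with $x_u$, and sum over $u,v\in U$. This gives
$$\sum_{v\in U}\|x_v\|^2=\Big\|\sum_{v\in U}x_v\Big\|^2+\sum_{\varnothing\ne S\subseteq T}(-1)^{|S|}\Delta_S,\tag{5}$$
where
$$\Delta_S=\sum_{u,v\in U}\Big\langle x_u,\ P_{T\setminus S}(u)P_{T\setminus S}(v)\prod_{i\in S}E_i(u,v)\,x_v\Big\rangle .$$

*Step 3: bounding the error terms.* Fix a nonempty $S\subseteq T$. For a multi-index $\beta=(\beta_i)_{i\in S}$, put $A_\beta(v)=\prod_{i\in S}A_{i,\beta_i}(v)$ and $B_\beta(v)=\prod_{i\in S}B_{i,\beta_i}(v)$. These operators and their transposes commute with every $P_{T\setminus S}(u)$. Therefore
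$$\Delta_S=\sum_\beta\Big\langle\sum_{u\in U}P_{T\setminus S}(u)A_\beta(u)x_u,\ \sum_{v\in U}P_{T\setminus S}(v)B_\beta(v)x_v\Big\rangle .$$
Use $|\langle a,b\rangle|\le\frac12(\|a\|^2+\|b\|^2)$, then (4) together with (1), and finally (C3):
$$|\Delta_S|\le c_S\sum_{v\in U}\sum_\beta\big(\|A_\beta(v)x_v\|^2+\|B_\beta(v)x_v\|^2\big)\le2\sum_{v\in U}\|x_v\|^2\prod_{i\in S}c_i\varepsilon_i(v).$$
Summing over $S$ and using (c), we obtain
$$\sum_{\varnothing\ne S\subseteq T}|\Delta_S|\le2\sum_{v\in U}\|x_v\|^2\Big(\prod_{i\in T}\big(1+c_i\varepsilon_i(v)\big)-1\Big)\le2\eta\sum_{v\in U}\|x_v\|^2 .$$
Together with (5), this proves (2). ∎

## 3. Graphs without short odd cycles

Fix positive integers $m$ and $w$. Call a graph *admissible* if it has at most $(3/2)^m$ vertices and no odd cycle of length at most $2m(w+1)+1$. Induced subgraphs of admissible graphs are admissible. A *weight* is a function $\mu:V\to(0,\infty)$, and we write $\mu(U)=\sum_{v\in U}\mu(v)$.

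**Lemma 6.** *Let $G$ be an admissible graph on $V\neq\varnothing$, with weight $\mu$. There are a vertex $z$ and an integer $\rho\ge0$ such that the sets*
$$K=\{v:\operatorname{dist}(z,v)\le\rho\},\qquad Y=\{v:\rho+1\le\operatorname{dist}(z,v)\le\rho+w+1\}$$
*satisfy $\mu(Y)\le\mu(K)/2$, and the distances from $z$ of any two adjacent vertices of $K\cup Y$ differ by exactly one.*

*Proof.* Choose $z$ of maximum weight. Let $M_j$ be the weight of the ball of radius $j(w+1)$ about $z$. If $M_{j+1}>\frac32M_j$ for all $0\le j<m$, then
$$\mu(V)\ge M_m>(3/2)^m\mu(z)\ge|V|\,\mu(z),$$
which is impossible. So $M_{j+1}\le\frac32M_j$ for some $j<m$. Take $\rho=j(w+1)$; then $\mu(Y)\le\mu(K)/2$.

Every vertex of $K\cup Y$ is within distance $m(w+1)$ of $z$. Two adjacent vertices at the same distance $t\le m(w+1)$ would give a closed walk of length $2t+1$, and hence an odd cycle of at most that length. This is excluded. ∎

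**Lemma 7.** *Every admissible graph has a random independent set that contains each vertex with probability at least $1/3$.*

*Proof.* We show by induction on $|V|$ that, for every weight $\mu$, there is an independent set of weight at least $\mu(V)/3$. This is trivial for $V=\varnothing$. Otherwise take $K$ and $Y$ from Lemma 6. The graph $G[K]$ is bipartite, so it has an independent set of weight at least $\mu(K)/2\ge\mu(K\cup Y)/3$. There are no edges between $K$ and $V\setminus(K\cup Y)$. We may therefore add the independent set that the induction hypothesis gives in $G-(K\cup Y)$.

By continuity, the statement extends to nonnegative $\mu$. The lemma follows from the minimax theorem. ∎

The next lemma constructs the matrix-valued approximate bipartition. The integer $h(v)$ counts the shells $Y$ that contain $v$ during the recursion.

**Lemma 8.** *Let $G$ be an admissible graph on $V$, with weight $\mu$. There are a space $H$, symmetric operators $\Gamma(v)$ on $H$, and a function $h:V\to\mathbb Z_{\ge0}$ such that:*

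1. *$\Gamma(v)^2=I$ and $\operatorname{tr}\Gamma(v)=0$ for every $v$;*
2. *the function $(u,v)\mapsto\Gamma(u)+\Gamma(v)$ has cost at most $\pi h/w$ on $G$;*
3. *$\sum_v\mu(v)2^{h(v)}\le2\mu(V)$.*

*Proof.* We use induction on $|V|$. If $V=\varnothing$, take $H=\mathbb R$. Otherwise take $z,\rho,K,Y$ from Lemma 6. Define a weight $\mu'$ on $V\setminus K$ by $\mu'=2\mu$ on $Y$ and $\mu'=\mu$ elsewhere. Since $z\in K$, the induction hypothesis applies to $G-K$ and $\mu'$. It gives $H'$, $\Gamma'$ and $h'$. Extend $\Gamma'$ and $h'$ by zero on $K$, and put
$$h=h'+\mathbf 1_Y.$$

*Property 3.* Since $\mu(Y)\le\mu(K)/2$,
$$\sum_v\mu(v)2^{h(v)}=\mu(K)+\sum_{v\notin K}\mu'(v)2^{h'(v)}\le\mu(K)+2\big(\mu(V)-\mu(K)+\mu(Y)\big)\le2\mu(V).$$

*Construction of $\Gamma$.* Put $\delta=\pi/(2w)$ and $\ell(v)=\operatorname{dist}_G(z,v)\in\{0,1,\dots,\infty\}$. Define
$$\theta_t=\begin{cases}0&\text{if }t\le\rho+1,\\ \delta\,(t-\rho-1)&\text{if }\rho+1\le t\le\rho+w+1,\\ \pi/2&\text{if }t\ge\rho+w+1.\end{cases}$$
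Let $a_t=\sin\theta_t$ and $b_t=(-1)^t\cos\theta_t$, with $b_\infty=0$. The function $v\mapsto b_{\ell(v)}$ is our version of Wang's cone vector. Let
$$Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad H=\mathbb R^2\otimes H',$$
and define
$$\Gamma(v)=b_{\ell(v)}\,Z\otimes I+a_{\ell(v)}\,X\otimes\Gamma'(v).$$

*Property 1.* The operator $\Gamma(v)$ is symmetric and has trace zero. For $v\in K$ it equals $\pm Z\otimes I$. For $v\notin K$, the operators $Z\otimes I$ and $X\otimes\Gamma'(v)$ anticommute and both square to $I$. Hence
$$\big(p\,Z\otimes I+q\,X\otimes\Gamma'(v)\big)^2=(p^2+q^2)I\qquad(v\notin K,\ p,q\in\mathbb R).\tag{6}$$
So $\Gamma(v)^2=I$ in both cases.

*Property 2.* Let $u,v$ be adjacent, with $s=\ell(u)$ and $t=\ell(v)$. Then
$$\Gamma(u)+\Gamma(v)=F_{s,t}(u)+a_t\,X\otimes\big(\Gamma'(u)+\Gamma'(v)\big),\tag{7}$$
where
$$F_{s,t}(u)=(b_s+b_t)\,Z\otimes I+(a_s-a_t)\,X\otimes\Gamma'(u).$$

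The first term of (7) vanishes unless both $u$ and $v$ lie in $Y$:

* If $u$ or $v$ lies in $K$, then $s,t\le\rho+1$, and $|s-t|=1$ by Lemma 6. So $a_s=a_t=0$ and $b_s=-b_t$.
* If $u$ or $v$ lies outside $K\cup Y$, then $s,t\ge\rho+w+1$. So $a_s=a_t=1$ and $b_s=b_t=0$.

If $u,v\in Y$, then by Lemma 6 the pair $(s,t)$ lies in
$$\Pi=\{(s,t):\ \rho+1\le s,t\le\rho+w+1,\ |s-t|=1\}.$$
For any $(s,t)\in\Pi$ and any $u$ with $\ell(u)=s$, the operator $F_{s,t}(u)$ is symmetric, and (6) gives
$$\|F_{s,t}(u)\|^2=(\cos\theta_s-\cos\theta_t)^2+(\sin\theta_s-\sin\theta_t)^2\le\delta^2 .$$
By Lemma 4, the first term of (7) has cost at most $2\delta\mathbf 1_Y=\pi\mathbf 1_Y/w$.

For the second term, let $A'_\beta,B'_\beta$ witness property 2 for $\Gamma'$ on $G-K$. Extend them by zero on $K$, and let $E'$ be the resulting kernel. Put
$$A_\beta(u)=X\otimes A'_\beta(u),\qquad B_\beta(v)=a_{\ell(v)}\,I\otimes B'_\beta(v).$$
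These maps satisfy (C3) with bound $\pi h'/w$. Their kernel is $a_{\ell(v)}X\otimes E'(u,v)$, which vanishes on the diagonal. On edges of $G-K$, this kernel equals the second term of (7). On an edge that meets $K$, both are zero, because $a_t=0$ there. So the second term has cost at most $\pi h'/w$.

Adding the two costs proves property 2. ∎

## 4. Proof of Theorem 2

Let $V=V(K_n)$, and let $G_1,\dots,G_k$ be the colour classes, viewed as graphs on $V$. They are admissible for the values of $m$ and $w$ in the theorem. Let $V_i$ be the set of non-isolated vertices of $G_i$. Each vertex $v$ lies in exactly $d(v)$ of the sets $V_i$.

*Spreading the errors.* We apply Lemma 8 to one colour at a time, giving more weight to vertices that have already accumulated a large error. Start with $\mu_0\equiv1$. Given $\mu_{i-1}$, apply Lemma 8 to $G_i[V_i]$ with the restriction of $\mu_{i-1}$, obtaining $H_i$, $\Gamma_i$ and $h_i$. Extend $h_i$ by zero outside $V_i$, and put
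$$\mu_i(v)=\begin{cases}2^{h_i(v)-1}\mu_{i-1}(v)&\text{if }v\in V_i,\\ \mu_{i-1}(v)&\text{if }v\notin V_i.\end{cases}$$
Property 3 gives $\mu_i(V)\le\mu_{i-1}(V)$. Hence, for every $v$,
$$2^{\sum_ih_i(v)-d(v)}=\mu_k(v)\le\mu_0(V)=n.$$
Since the exponent is an integer,
$$\sum_ih_i(v)\le D+\lfloor\log_2n\rfloor=\frac{w}{12}.\tag{8}$$

*The projections.* Put $P_i(v)=\frac12(I+\Gamma_i(v))$ for $v\in V_i$, and $P_i(v)=I$ for $v\notin V_i$. By property 1, these are orthogonal projections, and $P_i(v)$ has rank $\frac12\dim H_i$ when $v\in V_i$. For $v\in V_i$ we have $P_i(v)\Gamma_i(v)=\Gamma_i(v)P_i(v)=P_i(v)$. So for $u,v\in V_i$,
$$P_i(u)P_i(v)=\tfrac12\,P_i(u)\big(\Gamma_i(u)+\Gamma_i(v)\big)P_i(v).$$
Take the maps $A_\beta,B_\beta$ that witness property 2. Replace them by $A_\beta(v)P_i(v)/\sqrt2$ and $B_\beta(v)P_i(v)/\sqrt2$, and extend them by zero outside $V_i$. This shows that $(u,v)\mapsto P_i(u)P_i(v)$ has cost at most $\varepsilon_i=\pi h_i/(2w)$ on $G_i$, which is hypothesis (a) of Proposition 5.

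Lemma 7 gives hypothesis (b) with $c_i=3$. By (8),
$$\sum_ic_i\varepsilon_i(v)\le\frac{3\pi}{2w}\cdot\frac w{12}=\frac\pi8<\frac25,$$
which is hypothesis (c). Proposition 5 now gives
$$\sum_v2^{-d(v)}=\sum_v\prod_i\frac{\operatorname{rank}P_i(v)}{\dim H_i}\le1.\qquad∎$$

## 5. Proof of Theorem 3

Put $g_i=2n_i+1$. A set $V\subseteq\prod_i\mathbb Z_{g_i}$ is independent in the strong product exactly when any two distinct $u,v\in V$ satisfy $u_i-v_i=\pm1$ for some $i$. The set $\{0,1\}^k$ gives the lower bound.

For the upper bound, let $V$ be independent. Let $G_i$ join $u,v\in V$ when $u_i-v_i=\pm1$. The union of the $G_i$ is complete. Let $P_i(v)$ be the orthogonal projection of $\mathbb R^2$ onto the line at angle $\pi n_iv_i/g_i$. This line depends only on $v_i$ modulo $g_i$. If $u$ and $v$ are adjacent in $G_i$, then $P_i(u)P_i(v)$ depends only on $(u_i,v_i)$, and
$$\|P_i(u)P_i(v)\|=\cos\frac{\pi n_i}{g_i}=\sin\frac{\pi}{2g_i}\le\frac\pi{2g_i}.$$
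Lemma 4, with labels $\ell(v)=v_i$ and $\Pi=\{(s,s\pm1):s\in\mathbb Z_{g_i}\}$, gives hypothesis (a) with $\varepsilon_i\equiv\pi/g_i$.

Take a uniformly random rotation of an independent set of size $n_i$ in $C_{g_i}$. Its preimage under $v\mapsto v_i$ gives hypothesis (b) with $c_i=g_i/n_i$. Finally,
$$\sum_ic_i\varepsilon_i=\pi\sum_i\frac1{n_i}\le\frac\pi8<\frac25 .$$
Proposition 5 yields $|V|\,2^{-k}\le1$. ∎

## 6. Concluding remarks

Janzer and Yip [8, Section 3] observe that improving their estimate of the theta function can gain only a polynomial factor. Proposition 5 avoids this barrier because it does not bound a submultiplicative graph parameter. Hypothesis (c) limits the number of tensor factors, and within that limit the conclusion is exact. Some such limit is necessary, since the complement of every odd cycle has Shannon capacity greater than $2$ [2].

The bounds for the Erdős–Graham problem are now
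$$2^{\Omega(\sqrt{\log k})}\le L(k)\le100k^2 .$$
We have not determined the exact order of $L(k)$. In particular, it remains open whether $L(k)\ge k^c$ for some $c>0$. Lemma 8 is specific to bipartitions, so we also leave open whether a polynomial bound holds in the generalisation to $K_{r^k+1}$, $r\ge3$, studied in [11].
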